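\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\An{{\mathcal A}}
\newcommand\B{{\mathcal B}}
\newcommand\Co{{\mathcal C}}
\newcommand\Lp{{\mathcal L}}
\newcommand\W{{\mathcal W}}
\newcommand\Ss{{\mathcal S}}
\newcommand\Ja{{\mathcal J}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Ex{{\mathbb E}}
\newcommand\Da{{\mathbf D}}
\newcommand\wa{{\mathbf a}}
\newcommand\wb{{\mathbf b}}
\newcommand\ve{\varepsilon}
\newcommand\htop{h_{\rm top}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The optimal essential spectral radius]{The optimal essential
spectral radius for Anosov maps in any dimension}
\author{Claude}
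\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the infimum, over all Banach spaces of distributions, of the
essential spectral radius of the transfer operator of a transitive
$\Co^{r+1}$ Anosov diffeomorphism. The upper bound of Gou\"ezel and
Liverani was sharpened by Baladi and Tsujii to a pressure formula $Q_r$.
We prove matching lower bounds, in every dimension and for every $r>0$.
First, each such map is a $\Co^1$ limit of $\Co^{r+1}$ maps for which the
infimum tends to $Q_r$. Thus $Q_r$ is, at every map, the best bound that
is upper semicontinuous in the $\Co^1$ topology. Second, for a
$\Co^{r+1}$ generic map no space improves $Q_r$ by more than a factor
independent of $r$, and none improves it at all under an explicit entropy
condition. This condition holds for all large $r$ on a $\Co^1$ open and
dense set.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of Blank, Keller and Liverani \cite{BKL}, the fine
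statistical properties of Anosov diffeomorphisms have been studied by
letting the transfer operator act on anisotropic spaces of distributions.
For a $\Co^{r+1}$ map with expansion at least $\lambda$ and contraction
at least as strong as $\nu$, Gou\"ezel and Liverani
\cite[Theorem 2.3]{GL} constructed spaces $\B^{p,q}$, with $p$ an integer
and $p+q<r$, on which the essential spectral radius is at most
$\max(\lambda^{-p},\nu^q)$. Baladi and Tsujii allowed real $p$
\cite{BT1}, and then replaced the extreme rates by a topological pressure
\cite{BT2}. After optimizing in $p$ and $q$ they reach the number
$Q_r(T)$ found by Kitaev \cite{Ki} for dynamical determinants. Both
\cite[Remark 2.4]{GL}, in a special case, and \cite[Section 1.1]{BT2}
express the belief that their bound is optimal.

The lower bounds we know of concern other settings. For expanding maps,
the essential spectral radius on the particular space $\Co^r$ was
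computed in \cite{CI,GuL}. Bounds valid on large classes of spaces are
available when the map or the observables are discontinuous
\cite{BCJ,BCC,BS}. Closest to our question, J\'ez\'equel \cite{Je}
discussed the sharpness of \cite{BT2} through horseshoes with finitely
smooth weights whose determinants are not entire.

Here we consider the infimum $\rho(T)$ of the essential spectral radius
over \emph{all} Banach spaces, in arbitrary dimension. We show that every
transitive Anosov map satisfies
\[
\limsup_{T'\to T\text{ in }\Co^1}\rho(T')=Q_r(T),
\]
where $T'$ runs over $\Co^{r+1}$ maps. We also show that $\rho(T)=Q_r(T)$
for $\Co^{r+1}$ generic $T$, provided that the two measures which realize
$Q_r(T)$ have entropy at most their weakest stable, respectively
unstable, exponent. No conformality, bunching or regularity of the
foliations is assumed.

The basic idea is to perturb the map by a wave of frequency $N$ and size
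$N^{-r-1}$, and to measure the response of a correlation function. The
response is a sum over orbit segments, whose absolute values account for
$Q_r$. The difficulty is cancellation. Without conformality, the wave
cannot resolve the strong directions, so exponentially many segments pass
within one wavelength of each other. We select two horseshoes and remove
all the segments that leave them by averaging over small random
perturbations. For the remaining segments there are two methods. A
$\Co^1$ perturbation, based on the linearization theorem of Avila,
Crovisier and Wilkinson \cite{ACW}, puts them all in phase. When the
entropy is small, a $\Co^\infty$ perturbation separates most of them.

Section \ref{sec:results} states the results and reduces them to Lemma
\ref{lem:pairs} and Proposition \ref{prop:key}. Section \ref{sec:horse}
constructs the horseshoes. In Section \ref{sec:orbits} we write
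correlations as sums over orbits. Section \ref{sec:var} shows that a
small essential spectrum forces a small response. Section
\ref{sec:average} contains the averaging argument, and Section
\ref{sec:lower} produces a large response. The appendix checks the
entropy condition for large $r$.

\section{The optimal radius and the results}\label{sec:results}

Let $X$ be a closed connected Riemannian manifold of dimension $d$, and
let $r>0$ be real. Smooth means $\Co^\infty$. As in \cite{GL},
$\Co^{r+1}$ is the closure of the smooth maps in the corresponding
H\"older norm. Let $\An^{r+1}$ be the Baire space of transitive
$\Co^{r+1}$ Anosov diffeomorphisms of $X$. We write $d_s,d_u$ for the
stable and unstable dimensions, and use freely the classical hyperbolic
theory \cite{KH}. The transfer operator and the correlations of
$f,g\in\Co^\infty(X,\mathbb C)$ are
\[
\Lp f=(f\,|\det DT|^{-1})\circ T^{-1},\qquad
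\Cor_n(T)=\int f\cdot g\circ T^n=\int\Lp^nf\cdot g .
\]
A \emph{realization} of $\Lp$ is a bounded operator $L$ on a Banach space
$\B$, with continuous inclusions $\Co^\infty\subset\B\subset\mathcal D'$,
such that $L^nf=\Lp^nf$ for all $n$ and all smooth $f$. We define
$\rho(T)$ as the infimum of the essential spectral radii of all
realizations.

For an invariant probability measure $\mu$, let $h(\mu)$ be its entropy,
$J(\mu)=\int\log|\det DT|_{E^u}|\,d\mu$, and
\[
\chi^s(\mu)=\sup_{l}\frac{-1}l\int\log\|DT^{l}|_{E^s}\|\,d\mu,\qquad
\chi^u(\mu)=\sup_{l}\frac{-1}l\int\log\|DT^{-l}|_{E^u}\|\,d\mu .
\]
For ergodic $\mu$, the numbers $-\chi^s$ and $\chi^u$ are the negative
and the positive Lyapunov exponent closest to zero. Set
\begin{gather*}
P^s(q)=\max_\mu\,(h-J-q\chi^s),\qquad P^u(p)=\max_\mu\,(h-J-p\chi^u),\\
Q_r(T)=\exp\min_{p+q=r,\ p,q\geq0}\max\bigl(P^s(q),P^u(p)\bigr).
\end{gather*}
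Identify the invariant measures of nearby maps by structural stability.
The functions being maximized are then affine in $\mu$ and upper
semicontinuous in $(T,\mu)$. So the maxima are attained at ergodic
measures, and $Q_r$ is upper semicontinuous in the $\Co^1$ topology. By
\cite[Theorem 1.1]{BT2}, applied to $T^{-1}$ with the weight
$|\det DT^{-1}|$, for $p,q>0$ and $p+q<r$ there is a realization with
essential spectral radius at most $\exp\max(P^s(q),P^u(p))$. Hence
\begin{equation}\label{eq:BT}
\rho(T)\leq Q_r(T).
\end{equation}

We need another expression for $Q_r$. A \emph{datum} is a list
$\Da=(h_i,J_i,\chi_i)_{i=1,2}$ with $0\leq h_i\leq J_i$ and $\chi_i>0$.
Put
\[
\Phi(\Da)=\Bigl(\frac1{\chi_1}+\frac1{\chi_2}\Bigr)^{-1}
\Bigl(\frac{h_1-J_1}{\chi_1}+\frac{h_2-J_2}{\chi_2}-r\Bigr).
\]
We say that $\Da$ is \emph{carried by $T$} if there are ergodic measures
$\mu_1,\mu_2$ with
\[
h_i\leq h(\mu_i),\qquad J_i=J(\mu_i),\qquad
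\chi_1=\chi^s(\mu_1),\qquad\chi_2=\chi^u(\mu_2).
\]
When $p+q=r$, the number $\Phi(\Da)$ is a convex combination of
$h_1-J_1-q\chi_1$ and $h_2-J_2-p\chi_2$. The functions $P^s,P^u$ are
continuous, strictly decreasing and vanish at $0$. So the minimum in
$Q_r$ is attained where $P^s(q)=P^u(p)$. Ergodic measures $\mu_1,\mu_2$
realizing these two pressures will be called \emph{critical}. They show
that
\begin{equation}\label{eq:two}
Q_r(T)=\max\{e^{\Phi(\Da)}:\Da\text{ is carried by }T\}.
\end{equation}
Define also
\[
Q_r^-(T)=\sup\{e^{\Phi(\Da)}:\Da\text{ is carried by }T,\
h_1<\chi_1,\ h_2<\chi_2\}.
\]

Next we eliminate the Banach space. For $0<\varrho<1$ and an integer
$k\geq1$, let $F_{\varrho,k}$ be the set of $T\in\An^{r+1}$ for which
there is a monic polynomial $P(z)=\sum P_lz^l$ of degree $k$, with
$|P_l|\leq k$, such that
\begin{equation}\label{eq:F}
\Bigl|\sum_lP_l\Cor_{n+l}(T)\Bigr|\leq k\varrho^n|f|_{\Co^k}|g|_{\Co^k}
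\quad\text{for all }n\geq0\text{ and all smooth }f,g.
\end{equation}
This set is closed, since the polynomials form a compact set. Moreover,
\begin{equation}\label{eq:inF}
\rho(T)<\varrho\quad\Longrightarrow\quad T\in F_{\varrho,k}
\text{ for some }k.
\end{equation}
Indeed, some realization has finitely many eigenvalues of modulus
$\geq\varrho$ and no other spectrum there, so
$\|P(L)L^n\|\leq C\varrho^n$ for a monic $P$. The two inclusions involve
finitely many derivatives (the second by the Banach--Steinhaus theorem),
and the degree can be raised by multiplying $P$ by a power of $z$.

In Section \ref{sec:horse} we define a \emph{$(\Da,\ve)$-pair}: two
disjoint horseshoes whose entropies, unstable Jacobians and weakest rates
are given by $\Da$ up to $\ve$. We also define \emph{arithmetic pairs},
near which the dynamics is affine with rational translations. The two
main ingredients are the following.

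\begin{lem}\label{lem:pairs}
Let $\Da$ be carried by $T\in\An^{r+1}$, and let $\ve>0$.
\begin{enumerate}[(a)]
\item $T$ is a $\Co^{r+1}$ limit of smooth maps having a
$(\Da,\ve)$-pair.
\item $T$ is a $\Co^1$ limit of smooth maps having an arithmetic pair
whose datum is $\ve$-close to $\Da$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:key}
Let $\Da$ be a datum, $0<\varrho<e^{\Phi(\Da)}$ and $k\geq1$.
\begin{enumerate}[(a)]
\item If $h_1<\chi_1$ and $h_2<\chi_2$, there is $\ve>0$ such that every
smooth $T_0\in\An^{r+1}$ with a $(\Da,\ve)$-pair is a $\Co^{r+1}$ limit
of smooth maps outside $F_{\varrho,k}$.
\item Every smooth $T_0\in\An^{r+1}$ with an arithmetic pair of datum
$\Da$ is a $\Co^{r+1}$ limit of smooth maps outside $F_{\varrho,k}$, each
of which agrees with $T_0$ near the pair.
\end{enumerate}
\end{prop}

The lemma is proved in Section \ref{sec:horse} and the proposition in
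Sections \ref{sec:orbits}--\ref{sec:lower}. Together they give our two
theorems.

\begin{thm}\label{thm:env}
For every $r>0$ and every $T\in\An^{r+1}$,
\[
\limsup_{T'\to T}\rho(T')=Q_r(T),
\]
where $T'\in\An^{r+1}$ tends to $T$ in the $\Co^1$ topology. Thus $Q_r$
is the smallest $\Co^1$ upper semicontinuous function on $\An^{r+1}$ that
bounds $\rho$.
\end{thm}

\begin{proof}
The inequality $\leq$ follows from \eqref{eq:BT} and semicontinuity. Let
$0<\varrho<Q_r(T)$ and let $\mathcal U\subset\An^{r+1}$ be a $\Co^1$ open
set containing $T$. By \eqref{eq:two} and Lemma \ref{lem:pairs}(b), some
smooth $T_1\in\mathcal U$ has an arithmetic pair with
$e^{\Phi(\Da)}>\varrho$. Consider the smooth maps in $\mathcal U$ that
agree with $T_1$ on some neighborhood of the pair. Their $\Co^{r+1}$
closure $\mathcal V$ in $\mathcal U$ is a Baire space. By Proposition
\ref{prop:key}(b), each $F_{\varrho,k}\cap\mathcal V$ is nowhere dense in
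$\mathcal V$. By \eqref{eq:inF}, some $T'\in\mathcal V$ has
$\rho(T')\geq\varrho$.
\end{proof}

\begin{thm}\label{thm:gen}
For every $r>0$ and every $T$ in a residual subset of $\An^{r+1}$,
\[
e^{-\htop(T)}Q_r(T)\leq Q_r^-(T)\leq\rho(T)\leq Q_r(T).
\]
Moreover, for such $T$ one has $\rho(T)=Q_r(T)$ as soon as there are
critical measures with
\begin{equation}\label{eq:thin}
h(\mu_1)\leq\chi^s(\mu_1),\qquad h(\mu_2)\leq\chi^u(\mu_2).
\end{equation}
\end{thm}

\begin{proof}
Remove from $\An^{r+1}$ the boundaries of the sets $F_{\varrho,k}$ with
$\varrho$ rational. If a remaining $T$ had $\rho(T)<\varrho<Q_r^-(T)$
with $\varrho$ rational, it would be interior to some $F_{\varrho,k}$.
This contradicts Lemma \ref{lem:pairs}(a) and Proposition
\ref{prop:key}(a).

Now take the datum of two critical measures. Replacing both $h_i$ by $0$
lowers $\Phi$ by at most $\htop(T)$. Under \eqref{eq:thin}, an
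arbitrarily small decrease of the $h_i$ gives $h_i<\chi_i$, so that
$Q_r^-=Q_r$.
\end{proof}

On surfaces \eqref{eq:thin} is Ruelle's inequality. In higher dimension
it is the typical situation when the smoothness is high, as we show in
Appendix \ref{app}:

\begin{cor}\label{cor:large}
In any dimension, there is a $\Co^1$ open and dense set of transitive
Anosov diffeomorphisms, each of which has a $\Co^1$ neighborhood
$\mathcal U$ and a number $r_0$ with the following property. For every
$r\geq r_0$, the equality $\rho=Q_r$ holds on a residual subset of
$\mathcal U\cap\An^{r+1}$.
\end{cor}

\begin{rem}
For a hyperbolic toral automorphism with weakest rates $\lambda$ and
$\nu$, one has $Q_r=\min_{p+q=r}\max(\lambda^{-p},\nu^q)$. This is
$\lambda^{-r/2}$ if $\nu=\lambda^{-1}$. So Theorem \ref{thm:env} confirms
the guess in \cite[Remark 2.4]{GL} near every such automorphism.
\end{rem}

\begin{rem}
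When $Q_r^-<Q_r$ we do not determine the $\Co^{r+1}$ generic value of
$\rho$, and we do not claim that it is $Q_r$. Arithmetic pairs are
destroyed by smooth perturbations, and cancellations of the kind found by
Tsujii \cite{Ts} for semiflows may then lower the radius.
\end{rem}

\begin{rem}
The letters $C,C_l$ stand for constants that may vary from line to line.
They never depend on the length of the orbit, on the orbit itself, or on
the large parameter $t$ used below. In a bound $C_le^{Ct}$ on derivatives
of order $l$, the constant in the exponent does not depend on $l$.
\end{rem}

\section{Definition and properties of the horseshoes}\label{sec:horse}

A \emph{horseshoe} is an infinite, transitive, totally disconnected,
locally maximal hyperbolic set. It is conjugate to an irreducible
subshift of finite type. It is \emph{full of period $m$} if it is a
disjoint union $\Delta\cup\dots\cup T^{m-1}\Delta$, where $T^m|_\Delta$
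is conjugate to a full shift.

A compact invariant set has \emph{unstable type} $(J,\chi,\ve)$ if it has
a dominated splitting $E^u=E^c\oplus E^{uu}$, with $E^c\neq0$ the weaker
bundle and $E^{uu}$ possibly zero, and if for some $l\geq1$
\begin{equation}\label{eq:type}
\bigl|\tfrac1l\log|DT^lv|-\chi\bigr|<\ve,\qquad
\bigl|\tfrac1l\log|\det DT^l|_{E^u}|-J\bigr|<\ve
\end{equation}
at all its points and for all unit $v\in E^c$. \emph{Stable type} is
defined with $E^s=E^{ss}\oplus E^c$ and $DT^{-l}v$, the second inequality
being unchanged. A type is inherited by all nearby compact invariant sets
of $\Co^1$ close maps.

A \emph{$(\Da,\ve)$-pair} consists of disjoint full horseshoes
$\Lambda_i=\bigcup_lT^l\Delta_i$, $i=1,2$, of the same period $m$, such
that $|\htop(\Lambda_i)-h_i|<\ve$, $\Lambda_1$ has stable type
$(J_1,\chi_1,\ve)$, and $\Lambda_2$ has unstable type $(J_2,\chi_2,\ve)$.
It is \emph{arithmetic with datum $\Da$} if
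\begin{itemize}
\item it is a $(\Da,\ve)$-pair for every $\ve>0$;
\item the numbers $\beta_i=e^{m\chi_i}$ are integer powers of $2$;
\item in a smooth chart around $\Delta_i$, the map $T^m$ is locally of
the form $x\mapsto A_ix+b$, with $A_i$ a fixed diagonal matrix and
$b\in\mathbb Q^d$.
\end{itemize}

\subsection{Proof of Lemma \ref{lem:pairs}}
We use four published results. The first three are stated for
$T\in\An^{r+1}$.
\begin{enumerate}[(F1)]
\item \cite[Theorem 3.3]{ACW}, a version of Katok's theorem. Let $\mu$ be
ergodic with positive entropy and let $\ve'>0$. There is a horseshoe of
entropy $>h(\mu)-\ve'$, whose invariant measures lie in a prescribed
neighborhood of $\mu$. It has a dominated splitting with the dimensions
of the Oseledets splitting of $\mu$, and for some iterate the growth
rates in each bundle are uniformly $\ve'$-close to the corresponding
exponent.
\item \cite{WS}. The exponents of an ergodic measure are approximated by
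those of periodic orbits.
\item \cite[Theorem B]{ACW}. Given a horseshoe $\Lambda$, there is a
$\Co^1$ small perturbation, supported close to $\Lambda$, with a
horseshoe close to $\Lambda$ of entropy $>\htop(\Lambda)-\ve'$, near
which the map is locally affine in a chart, with constant diagonal linear
part.
\item Krieger's theorem \cite[Theorem 10.1.1]{LM}. An irreducible
subshift of finite type embeds in another one if it has smaller entropy
and, for each $n$, no more points of least period $n$.
\end{enumerate}
By (F4), a horseshoe of entropy $>h>0$ contains a full horseshoe of
period $m$ on $\lfloor e^{mh}\rfloor$ symbols, whenever $m$ is a large
multiple of its period.

(a) If $h(\mu_i)>0$, then (F1) gives a horseshoe of the required type and
of entropy $>\max(0,h_i-\ve)$. It persists when $T$ is smoothed.

If $h(\mu_i)=0$, then (F2) gives a periodic orbit $\gamma$ of the
required type. Smooth $T$ and choose a point homoclinic to $\gamma$.
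After a small perturbation of the derivative at this point, the flags of
$E^u$ and $E^s$ determined by its past and by its future are in general
position. The splitting over $\gamma$ by moduli of eigenvalues then
extends to a dominated splitting over the closure of the homoclinic
orbit. This closure has only one invariant probability measure, so it has
the type of $\gamma$, and so do the horseshoes close to it.

Choose distinct ergodic measures of entropy $>\max(0,h_i-\ve)$ on the two
horseshoes, and apply (F1) to them with disjoint neighborhoods. The new
horseshoes have no common invariant measure, so they are disjoint.
Conclude with (F4).

(b) Apply (F3) to both horseshoes of the pair from (a). Replace the
charts by close smooth ones. Change the diagonal matrices slightly, so
that the moduli of their entries are rational powers of $2$. Glue the
resulting affine formulas to a smooth approximation of the map. All these
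changes are $\Co^1$ small, so the horseshoes and their types persist.
Next use (F4), with $m$ even and divisible by the denominators of these
rational powers. Near $\Delta_i$ the map $T^m$ has finitely many
translation parts. We make them rational by precomposing the map with
small, locally constant translations near $\Delta_i$, cut off away from
the rest of the pair. \qed

\subsection{A connection between the horseshoes}
Until the end of Section \ref{sec:lower}, $T_0$ is as in Proposition
\ref{prop:key}, and ``case (a)'' and ``case (b)'' refer to that
statement. In both cases we have a $(\Da,\ve)$-pair, where $\ve$ will be
specified in Section \ref{sec:var}.

Let $z_i\in\Delta_i$ be coded by the constant sequence $0$. Since $T_0$
is topologically mixing, there is $z\in W^u(z_1)\cap W^s(z_2)$. The
compact sets
\[
\Gamma_-=\Lambda_1\cup\{T_0^lz:l<0\},\qquad\{z\},\qquad
\Gamma_+=\Lambda_2\cup\{T_0^lz:l>0\}
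\]
are disjoint. Let $\Gamma$ be their union. Take small open neighborhoods
$U_-,U_0,U_+$ of them, with disjoint closures and with union $U$. We may
assume that $T_0(U_0\cup U_+)$ does not meet $U_-\cup U_0$, and that the
maximal invariant sets in $\overline{U_-}$ and $\overline{U_+}$ are
$\Lambda_1$ and $\Lambda_2$. An orbit segment in $U$ which visits $U_0$
is therefore in $U_-$ before the visit and in $U_+$ after it.

In case (b), let $\ell_1$ be a weakest stable coordinate near $\Delta_1$
and $\ell_2$ a weakest unstable coordinate near $\Delta_2$. We may assume
that the corresponding entries of $A_i$ are positive, as they are in the
construction above, and we include this in the definition of an
arithmetic pair. After multiplying the $\ell_i$ by constants,
\begin{equation}\label{eq:arith}
\ell_1\circ T_0^{-m}-\beta_1\ell_1\in2\pi\Z,\qquad
\ell_2\circ T_0^{m}-\beta_2\ell_2\in2\pi\Z
\end{equation}
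near $\Delta_1$ and $\Delta_2$ respectively. Fix $l_*$ so large that
$T_0^{\mp ml}z$ is very close to $z_1$, respectively $z_2$, for
$l\geq l_*$. In case (a) put $l_*=0$.

\begin{lem}\label{lem:slow}
There is a smooth $\phi:X\to\R$ such that, if $U$ is small enough, the
following holds for $T$ close to $T_0$ in $\Co^1$. If $x\in U_0$,
$Tx,\dots,T^lx\in U_+$, and $F$ is a $d_u$-plane close to $E^u(x)$, then
\[
\|d\phi\circ(DT^l|_F)^{-1}\|\geq C^{-1}e^{-l(\chi_2+\ve)},\qquad
\|(DT^l|_F)^{-1}\|\leq Ce^{-l(\chi_2-\ve)}.
\]
The same holds with $T^{-1},U_-,E^s,\chi_1$. In case (b) one can take,
near $z$,
\begin{equation}\label{eq:phi}
\phi=\beta_1^{-l_*}\ell_1\circ T_0^{-ml_*}
+\beta_2^{-l_*}\ell_2\circ T_0^{ml_*}.
\end{equation}
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:type}, domination and continuity.
Over $\Lambda_2$, a narrow cone in $(E^u)^*$ around the annihilator of
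$E^{uu}$ is strictly invariant under an iterate of
$\psi\mapsto\psi\circ DT_0^{-1}$. In it covectors contract at a rate less
than $\chi_2+\ve$. These properties extend to nearby points, planes and
maps. So the lower bound holds provided that $d\phi(z)|_{E^u}$ enters the
interior of this cone under a large iterate. This and the symmetric
condition on $d\phi(z)|_{E^s}$ can be prescribed independently.

In \eqref{eq:phi}, the first term is constant along $W^u(z)$ near $z$. So
the forward iterates of $d\phi(z)|_{E^u}$ under $T_0^m$ are eventually
multiples of $d\ell_2|_{E^u}$, and they enter the cone. The stable side
is symmetric.
\end{proof}

Finally, fix a smooth vector field $\mathbf v$ with
$\mathbf v(z)\in E^u(z)$ and $d\phi(\mathbf v)(z)=1$.

\section{Description of the correlations}\label{sec:orbits}

We parametrize orbit segments by a stable coordinate at the start and an
unstable coordinate at the end, as in Rugh's work \cite{Ru}. Let
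$\pi_1,\pi_2$ be smooth submersions, from neighborhoods of $z_1,z_2$ to
$\R^{d_s},\R^{d_u}$, whose zero sets are $W^u_{\rm loc}(z_1)$ and
$W^s_{\rm loc}(z_2)$. In case (b) they are affine, with first components
$\ell_i-\ell_i(z_i)$. Let $D_i\subset\pi_i^{-1}(0)$ be discs around
$z_i$, so small that $T_0^{-l}D_1\subset U_-$ and $T_0^lD_2\subset U_+$
for all $l\geq-ml_*$. Set
\[
\W_n=D_1\cap T_0^{-n}D_2,\qquad w_i=T_0^iw\quad(w\in\W_n).
\]
Let $\theta_i\geq0$ be smooth functions equal to $1$ near $z_i$, with
sufficiently small supports. For $y=(y_1,y_2)\in\R^{d_s}\times\R^{d_u}$
put $|y|=\max|y_i|$.

\begin{lem}\label{lem:bv}
The following holds for $T$ in a $\Co^1$ neighborhood of $T_0$ and $y$ in
a neighborhood of $0$, both independent of $n$.
\begin{enumerate}
\item For $w\in\W_n$ there is a unique $T$-orbit $x_0,\dots,x_n$ close to
$w_0,\dots,w_n$ with $\pi_1(x_0)=y_1$ and $\pi_2(x_n)=y_2$. It satisfies
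$d(x_i,w_i)\leq C(|y|+d_{\Co^0}(T,T_0))$.
\item The set $\W_n$ is uniformly $(n+1)$-separated, so
$\#\W_n\leq Ce^{Cn}$. If $f,g$ are supported in the supports of
$\theta_1,\theta_2$, then
\begin{equation}\label{eq:sum}
\Cor_n(T)=\sum_{w\in\W_n}\int f(x_0)g(x_n)\Ja\,dy,
\end{equation}
where $\Ja$ is the Jacobian of $y\mapsto x_0$.
\item If $T$ belongs to a family with boundedly many parameters which is
bounded in $\Co^\infty$, then the derivatives of order $l\geq1$ of $x_i$,
in $y$ and in the parameters, are bounded by $C_l$.
\end{enumerate}
The map may also depend on the step $i$.
\end{lem}

\begin{proof}
Use uniformly smooth charts at the points $w_i$, adapted to
$E^s\oplus E^u$. At the two ends use $\pi_1$ as the stable coordinate and
$\pi_2$ as the unstable coordinate. Linearize the system $x_i=Tx_{i-1}$,
$\pi_1(x_0)=y_1$, $\pi_2(x_n)=y_2$ at $(w,T_0)$. The stable component is
solved forward in time and the unstable one backward, by geometric
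series. So the inverse on $\ell^\infty$ is bounded independently of $n$
and $w$. The implicit function theorem gives (1) and (3), and uniqueness
gives the separation.

A $T$-orbit joining the two supports is an approximate solution of the
system for $T_0$ and $y=0$. By the same argument it is close to exactly
one element of $\W_n$. Now \eqref{eq:sum} is a change of variables.
\end{proof}

Along the orbit $(x_i)$ put $E_i^u=DT^i\ker D\pi_1(x_0)$ and
$E_i^s=DT^{i-n}\ker D\pi_2(x_n)$, with projections $\Pi_i^u,\Pi_i^s$.
These planes tend to $E^u(w_i),E^s(w_i)$, uniformly, as $y\to0$ and
$T\to T_0$. They are contracted by $DT^{-l}$, respectively $DT^l$, by a
factor $C\lambda^{-l}$ with $\lambda>1$. We have
\begin{equation}\label{eq:dy}
\partial_{y_1}x_j=DT^j(D\pi_1|_{E_0^s})^{-1},\qquad
\partial_{y_2}x_j=DT^{j-n}(D\pi_2|_{E_n^u})^{-1}.
\end{equation}
Up to a smooth positive function of $x_0$, the Jacobian $\Ja$ equals
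$|\det(D\pi_2\,DT^n|_{E_0^u})|^{-1}$. If $y$ is fixed and the $i$-th step
is displaced infinitesimally by $v_i\in T_{x_i}X$, for $1\leq i\leq n$,
then
\begin{equation}\label{eq:green}
\dot x_j=\sum_iG_{ji}v_i,\qquad
G_{ji}=\begin{cases}DT^{j-i}\Pi_i^s&\text{if }i\leq j,\\
-DT^{j-i}\Pi_i^u&\text{if }i>j.\end{cases}
\end{equation}
Formulas \eqref{eq:dy} and \eqref{eq:green} are checked by substitution
in the linearized system.

\section{An upper bound for the response}\label{sec:var}

We prove Proposition \ref{prop:key} by contradiction. So we assume:
\begin{enumerate}
\item[(H)] $F_{\varrho,k}$ contains all smooth maps which are $\Co^{r+1}$
close to $T_0$ and, in case (b), agree with $T_0$ near
$\Lambda_1\cup\Lambda_2$.
\end{enumerate}

\subsection{Scales and perturbations}
Choose $\alpha\in(0,1)$ with
\begin{equation}\label{eq:alpha}
\alpha(r+2k+2d+1)<(\chi_1^{-1}+\chi_2^{-1})(\Phi(\Da)-\log\varrho).
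\end{equation}
For large $t$, set
\begin{gather*}
M=\lfloor e^{\alpha t}\rfloor,\qquad N=Me^t,\qquad\delta=M^{-2/3},\qquad
\eta=e^{-t^{2/3}},\\
n_i=m\lfloor t/(m\chi_i)\rfloor,\qquad\bar n=n_1+n_2 .
\end{gather*}
All orbit lengths will be $O(t)$. A quantity is \emph{negligible} if it
is $O(e^{-At})$ for every $A$. A sum of $e^{Ct}$ uniformly negligible
terms is negligible.

We write $A\lessapprox B$ if $A\leq e^{C_*\ve t}B$ for large $t$, where
$C_*$ depends only on $\Da,d,r,k$. We write $A\approx B$ if
$A\lessapprox B\lessapprox A$. Finitely many constants $C_*$ occur, and
we choose $\ve$ so small that all the factors $e^{C_*\ve t}$ are
sufficiently small powers of $M$. This choice does not depend on $T_0$.

Let $c\in(0,1/20)$ be a constant, and let $\sigma$ be either a small
constant or $e^{-C_1\sqrt t}$. They are fixed in Section \ref{sec:lower}.
Take a maximal $c\sigma$-separated set $\Xi\subset X$. For $\xi\in\Xi$
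choose vector fields $Y_{\xi,1},\dots,Y_{\xi,d}$ of length at most $1$,
supported in $B(\xi,3c\sigma)$, orthonormal on $B(\xi,2c\sigma)$, with
derivatives of order $l$ bounded by $C_l\sigma^{-l}$. Write
$T^Y(x)=\exp_{Tx}Y(Tx)$, and
\[
Y_\omega=\sum\omega_{\xi,i}Y_{\xi,i},\qquad T_\omega=T_0^{Y_\omega},
\qquad|\omega|=\max|\omega_{\xi,i}|.
\]
From now on $|\omega|\leq2\eta$, $|y|\leq\eta$, and $x_i$ denotes the
orbit of Lemma \ref{lem:bv} for $T=T_\omega$. As $t\to\infty$, we have
$T_\omega\to T_0$ in $\Co^\infty$ and $d(x_i,w_i)=o(\sigma)$. We call
$\omega$ \emph{allowed} if we are in case (a), or if $Y_\omega$ vanishes
near $\Lambda_1\cup\Lambda_2$.

Let $s$ denote boundedly many coordinates of $\omega$, or the parameter
of a line $\omega+s\omega'$ with $|\omega'|\leq1$. By Lemma
\ref{lem:bv}(3), derivatives of order $l$ of $x_i$ in $(y,s)$ are at most
$C_l\eta^{-l}$, hence at most $C_le^t$. We use two elementary facts.

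\emph{Interpolation.} Let $\psi$ be defined on a ball or cube of size
$\eta$, with $|\partial^l\psi|\leq C_le^{Ct}$ for all $l$. If
$|\psi|\leq\gamma$ and $\gamma\geq e^{-Ct}$, then
$|\partial^l\psi|\leq C_le^{\ve t}\gamma$. This follows from
\[
|\partial^l\psi|_\infty\leq C_{l'}\bigl(\eta^{-l}|\psi|_\infty
+|\psi|_\infty^{1-l/l'}|\partial^{l'}\psi|_\infty^{l/l'}\bigr)
\]
with $l'$ large.

\emph{Nonstationary phase.} Let $\psi$ be compactly supported in the unit
ball, with $|\partial^l\psi|\leq C_le^{Ct}R^l$. Let $\Psi$ be real, with
$|\nabla\Psi|\geq S$ and $|\partial^l\Psi|\leq C_lSR^{l-1}$ for $l\geq2$
on the support of $\psi$. Integration by parts gives
$|\int\psi e^{\imath\Psi}|\leq C_le^{Ct}(R/S)^l$. This is negligible if
$R/S\leq M^{-1/5}$.

\subsection{The response to a wave}
Given $\zeta=(\zeta_1,\zeta_2)\in\R^{d_s}\times\R^{d_u}$ with
$|\zeta_1|\approx|\zeta_2|\approx M$, we use the observables
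\[
f=\theta_1\,\vartheta(\pi_1/\delta)\,e^{\imath\zeta_1\cdot\pi_1},\qquad
g=\theta_2\,\vartheta(\pi_2/\delta)\,e^{\imath\zeta_2\cdot\pi_2}.
\]
Here $\vartheta\geq0$ denotes a smooth function supported in the unit
ball and equal to $1$ near $0$. An \emph{amplitude} is a complex function
$u$ supported in $U_0$, with $|D^lu|\leq C_l(NM^{-1/2})^l$ for $l\geq0$.
It defines the wave
\[
V=N^{-1}u\,e^{-\imath N\phi}\,\mathbf v .
\]
The \emph{response} $\Cor_n'(\omega,u)$ is the derivative of
$\Cor_n(T_\omega^{\tau V})$ at $\tau=0$, extended to complex $V$ by
linearity. It equals $\sum_{w\in\W_n}\sum_{j=1}^nI_{w,j}$, where
\begin{equation}\label{eq:I}
\begin{split}
I_{w,j}&=\int f(x_0)\,dg(x_n)\,DT^{n-j}V(x_j)\,\Ja\,dy\\
&=\int\mathcal H\,u(x_j)\,e^{\imath(\zeta\cdot y-N\phi(x_j))}\,dy .
\end{split}
\end{equation}
The function $\mathcal H$ is supported in $|y|\leq\delta$. Since
$DT^{n-j}$ is a product of $O(t)$ matrices $DT(x_i)$, it satisfies
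$|\partial_y^l\partial_s^{l'}\mathcal H|\leq C_{l,l'}e^{Ct}\delta^{-l}$.

Formula \eqref{eq:I} will serve for error terms. For main terms we use
\begin{equation}\label{eq:main}
I_{w,j}=\int_{|y|\leq\delta}\Bigl[\imath f(x_0)g(x_n)
(ue^{-\imath N\phi})(x_j)\,d\phi(\Pi_j^u\mathbf v)+O(M^{-1/2})\Bigr]
\Ja\,dy .
\end{equation}
To prove it, note that $I_{w,j}$ is the derivative of the $w$ term in
\eqref{eq:sum} when only the $j$-th step is perturbed. Differentiate at
fixed $y$. By \eqref{eq:green}, $\dot x_i=O(1/N)$. If $B_i$ is the
derivative of the $i$-th step, then
\[
\dot\Ja/\Ja=-\sum_i\tr(\Pi_i^u\dot B_iB_i^{-1})+O(1/N)
=-\tr(\Pi_j^uDV(x_j))+O(n/N).
\]
The variation of $f(x_0)g(x_n)$ is $\lessapprox M/N$. Finally
$DV=-\imath ue^{-\imath N\phi}\,\mathbf v\otimes d\phi+O(M^{-1/2})$, which
gives \eqref{eq:main}. We take $U_0$ so small that
$d\phi(\Pi_j^u\mathbf v)\geq1/2$ when $x_j\in U_0$.

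\begin{lem}\label{lem:late}
Suppose that, for $i=1$ or $i=2$, one has
$N\|\partial_{y_i}x_j\|\lessapprox M^{3/4}$ for all $|y|\leq\eta$. Then
$I_{w,j}$ is negligible. The same holds with $\overline V$ in place of
$V$.
\end{lem}

\begin{proof}
By interpolation, the higher $y_i$-derivatives of $x_j$ obey the same
bound. So the $y_i$-gradient of the phase in \eqref{eq:I} is at least
$|\zeta_i|/2\approx M$, and nonstationary phase applies with
$R=\delta^{-1}=M^{2/3}$.
\end{proof}

\begin{lem}\label{lem:upper}
Under {\rm(H)}, for $t$ large, $\omega$ allowed and $u$ an amplitude,
\[
|\Cor'_{\bar n}(\omega,u)|\leq\varrho^{\bar n}N^rM^{2k+1}.
\]
\end{lem}

\begin{proof}
We treat the real and imaginary parts of $V$ separately, and call either
of them $V$. Let $\tau_0=N^{-r}e^{-\ve t}$, and let $a_n$ be $\tau_0$
times the response at time $n$. Since $|V|_{\Co^{r+1}}\leq CN^r$,
assumption (H) gives $T_\omega^{\tau V}\in F_{\varrho,k}$ for
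$|\tau|\leq\tau_0$.

Take $n_*=\lceil C_2t\rceil>\bar n$ with $C_2$ large. If
$n_*\leq n\leq2n_*$, then for each $j$ one of the two derivatives in
\eqref{eq:dy} is at most $C\lambda^{-n/2}\leq1/N$. By Lemma
\ref{lem:late}, $a_n$ is negligible for these $n$.

After dilating all the charts by $N$, the family $T_\omega^{\tau V}$ has
bounded derivatives of all positive orders. So Lemma \ref{lem:bv}(3)
gives $|\partial_\tau^lx_i|\leq C_l/N$ and
$|\partial_\tau^l\partial_yx_i|\leq C_l$. As
$|D^lf|,|D^lg|\leq C_lN^l$, formula \eqref{eq:sum} yields
\[
|\partial_\tau^l\Cor_n(T_\omega^{\tau V})|\leq C_le^{Ct}
\qquad(n\leq2n_*).
\]
Use Lagrange interpolation at the points $\tau_i=i\tau_0/q$,
$0\leq i\leq q$. There are constants $c_i$, depending only on $q$, with
\[
a_n=\sum_ic_i\Cor_n(T_\omega^{\tau_iV})+O(e^{Ct}\tau_0^{q+1}).
\]
Fix $q$ so that the error is $O(\varrho^{2n_*})$. Let $P$ be the product
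of the polynomials in \eqref{eq:F} for these $q+1$ maps. It is monic, of
degree $D=k(q+1)$, with bounded coefficients, and
\[
\Bigl|\sum_lP_la_{n+l}\Bigr|\lessapprox M^{2k}\varrho^n
\qquad(0\leq n\leq n_*).
\]

Put $A(x)=\sum_{n\leq n_*+D}a_nx^n$ and $P^*(x)=x^DP(1/x)$. The
coefficient of $x^n$ in $P^*A$ is $\lessapprox M^{2k}\varrho^n$. For
$D\leq n\leq n_*+D$ this is the last inequality. The earlier coefficients
are bounded, and the later ones are negligible. Choose a circle centered
at $0$, of radius between $(1-1/t)/\varrho$ and $1/\varrho$, at distance
at least $1/(Ct)$ from the zeros of $P^*$. Since $P^*(0)=1$, we have
$|P^*|\geq(Ct)^{-D}$ on it, and so $|A|\lessapprox M^{2k}$ there.
Cauchy's formula gives $|a_{\bar n}|\lessapprox M^{2k}\varrho^{\bar n}$.
Divide by $\tau_0$.
\end{proof}

\section{Random perturbations}\label{sec:average}

In this section $n=\bar n$. Fix an integer $l_0$, large in terms of the
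contraction constants of Section \ref{sec:orbits}. Fix an open set
$U'\supset\Gamma$ with $T_0^l\overline{U'}\subset U$ for $|l|\leq l_0+1$.

Let $K$ be a compact set whose $\sigma$-neighborhood lies in $U'$. Let
$B\subset U_0$ be an open ball centered on $K$, of radius at most
$\sigma$ and comparable to $\sigma$. A coordinate $\omega_{\xi,i}$ is
\emph{free} if $d(\xi,K)\geq\sigma/2$. The corresponding vector field
vanishes on the $\sigma/3$-neighborhood of $K$.

Consider $w\in\W_n$ and $j$ with $w_j\in B$. Among the $i\in[1,n]$ with
$d(w_i,K)\geq\sigma$, let $i_+$ be the first after $j$ and $i_-$ the last
before $j$. We call them the \emph{exits}. If neither exists, $(w,j)$ is
\emph{trapped}. We assume that all exits satisfy
\begin{equation}\label{eq:exit}
\begin{aligned}
d(w_i,w_{i_+})&\geq5c\sigma&&\text{for }j\leq i\leq i_++l_0,\ i\neq i_+,\\
d(w_i,w_{i_-})&\geq5c\sigma&&\text{for }i_--l_0\leq i\leq j,\ i\neq i_-.
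\end{aligned}
\end{equation}

Suppose that $(w,j)$ is not trapped. For each exit choose
$\xi_\pm\in\Xi$ within $c\sigma$ of $w_{i_\pm}$. Let $s$ be the $d$ or
$2d$ coordinates attached to these points; they are free. Put
\[
\gamma=\max\bigl(e^{-(j-i_-)\chi_1},e^{-(i_+-j)\chi_2}\bigr),
\]
omitting a term if the exit does not exist.

\begin{lem}\label{lem:kick}
For $|y|\leq\eta$ and $|\omega|\leq2\eta$ one has
$|\nabla_s\phi(x_j)|\gtrapprox\gamma$, and
$|\partial_s^lx_j|\lessapprox\gamma$ for each $l\geq1$.
\end{lem}

\begin{proof}
The fields at $\xi_+$ affect the $i$-th step only if
$d(w_i,w_{i_+})<5c\sigma$. Now $w_{i_+}\in U_+$, while $w_i\in U_-$ for
$i_--l_0\leq i<j$, or for all $1\leq i<j$ if $i_-$ does not exist. By
\eqref{eq:exit}, the affected steps are therefore $i_+$ and possibly some
$i>i_++l_0$ or $i<i_--l_0$. The symmetric statement holds for $\xi_-$.

Put $\psi_i=d\phi(x_j)\circ G_{ji}$. For $i>i_+$ we have
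$G_{ji}=G_{ji_+}DT^{i_+-i}\Pi_i^u$. Hence
\[
|\psi_i|\leq C\lambda^{-(i-i_+)}|\psi_{i_+}|,\qquad
\|G_{ji}\|\leq C\lambda^{-(i-i_+)}\|G_{ji_+}\|,
\]
and likewise for $i<i_-$. By Lemma \ref{lem:slow},
$\max_\pm|\psi_{i_\pm}|\approx\max_\pm\|G_{ji_\pm}\|\approx\gamma$. So
\eqref{eq:green} gives $|\partial_sx_j|\lessapprox\gamma$, and
interpolation gives the higher derivatives.

At a given $(y,\omega)$, let $i_*$ be the exit with the larger
$|\psi_{i_*}|$. At the step $i_*$, the $d$ coordinates attached to this
exit produce an almost orthonormal frame of displacements. The other
affected steps contribute at most $C\lambda^{-l_0}|\psi_{i_*}|$ to the
gradient of $\phi(x_j)$ in these coordinates. For $l_0$ large, this
gradient is thus at least $|\psi_{i_*}|/2$.
\end{proof}

Given $|\omega^0|\leq\eta$, to \emph{randomize} some coordinates means to
add to each of them $M^{-1/2}$ times an independent variable with a fixed
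smooth density supported in $[-1,1]$.

\begin{lem}\label{lem:average}
Randomize the free coordinates of $\omega^0$. Let $u$ be a nonrandom
amplitude supported in the concentric ball $\frac12B$. Then, up to a
negligible error,
\[
\Ex\Cor'_{\bar n}(\omega,u)=\sum_{(w,j)\text{ trapped}}\Ex I_{w,j}.
\]
\end{lem}

\begin{proof}
If $w_j\notin B$, then $I_{w,j}=0$. Let $(w,j)$ have an exit.

Suppose first that $N\gamma\leq M^{3/4}$. If $i_+$ exists, \eqref{eq:dy}
and Lemma \ref{lem:slow} give $\|\partial_{y_2}x_j\|\lessapprox\gamma$.
If $i_-$ exists, the same holds for $\partial_{y_1}x_j$. So $I_{w,j}$ is
negligible by Lemma \ref{lem:late}.

Suppose now that $N\gamma>M^{3/4}$. In \eqref{eq:I}, integrate first in
$s$ against its density. By Lemma \ref{lem:kick}, nonstationary phase
applies with $S\approx N\gamma$ and
$R\approx M^{1/2}+N\gamma M^{-1/2}$. The two terms in $R$ come from the
density and from $u(x_j)$. Since $R/S\lessapprox M^{-1/4}$, the mean of
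$I_{w,j}$ is negligible.

These estimates are uniform, and there are at most $e^{Ct}$ pairs
$(w,j)$.
\end{proof}

\section{Lower bounds for the response}\label{sec:lower}

For arbitrarily large $t$ we will find $\zeta$, an allowed $\omega$ and
an amplitude $u$ such that
\begin{equation}\label{eq:goal}
|\Cor'_{\bar n}(\omega,u)|\geq M^{-2d}e^{n_1(h_1-J_1)+n_2(h_2-J_2)}.
\end{equation}
Compare this with Lemma \ref{lem:upper}, take logarithms, divide by $t$
and let $t\to\infty$. The result contradicts \eqref{eq:alpha}. So
\eqref{eq:goal} proves Proposition \ref{prop:key}.

Both cases use the following orbits. Fix a large $l_1$. Let $\wa,\wb$ be
words of lengths $n_1/m,n_2/m$ in the alphabets of $\Delta_1,\Delta_2$,
each beginning and ending with $l_1$ zeros. Consider the pseudo-orbit
which follows $\wa$ in $\Lambda_1$, switches during the final zeros to
the orbit of $z$, is at $z$ at time $n_1$, and then follows $\wb$ in
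$\Lambda_2$. It is shadowed by a point $w(\wa,\wb)\in\W_{\bar n}$. Let
$\Ss$ be the set of these points. If $l_1$ is large, they are distinct,
their orbits are as close as we wish to $\Gamma$, and
$w_0,w_{n_1},w_{\bar n}$ are as close as we wish to $z_1,z,z_2$. In
particular $\theta_1(x_0)\theta_2(x_{\bar n})=1$. By \eqref{eq:type}, if
$U$ is small,
\begin{equation}\label{eq:count}
\#\Ss\approx e^{n_1h_1+n_2h_2},\qquad\Ja\approx e^{-n_1J_1-n_2J_2}.
\end{equation}
The second estimate holds for every $w\in\W_{\bar n}$ with
$w_1,\dots,w_{\bar n}\in U'$ and $w_{n_1}\in U_0$.

\subsection{Proof of \eqref{eq:goal} in case (b)}
The mechanism is the classical one that prevents the Fourier transform of
the middle third Cantor measure from decaying.

Take $K=\Gamma$ and let $\sigma$ be a small constant. If \eqref{eq:exit}
failed at $i_+$, the Anosov closing lemma would give a periodic orbit in
$U_+$ passing within $Cc\sigma$ of $w_{i_+}$. This orbit lies in
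$\Lambda_2\subset K$, which is impossible if $c$ is small. The same
applies at $i_-$.

Let $B$ be a fixed ball centered at $z$. If $(w,j)$ is trapped, its orbit
is in $U_-$ at all times before $j$ and in $U_+$ at all times after $j$.
By local maximality, $w_i$ is within $\sigma/4$ of
$\Lambda_1\cup\Lambda_2$ unless $|i-j|$ is bounded. Choose $B$ so small
that, for these remaining $i$, $w_i$ is within $\sigma/4$ of
$T_0^{i-j}z$. Then the free coordinates do not affect trapped orbits.
Moreover $j\in m\Z$ and $ml_*\leq j\leq\bar n-ml_*$, and \eqref{eq:arith}
applies to the orbit before time $j-ml_*$ and after time $j+ml_*$.

Let $u\geq0$ be a fixed smooth function supported in $\frac12B$ and equal
to $1$ near $z$. Choose $t$ with $e^t=\beta_1^{n_1/m}=\beta_2^{n_2/m}$.
There are arbitrarily large such $t$, because the $\beta_i$ are powers of
$2$. Take $\zeta_i=(M,0,\dots,0)$, and randomize the free coordinates of
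$\omega^0=0$. All the resulting $\omega$ are allowed.

Let $(w,j)$ be trapped. By \eqref{eq:arith} and \eqref{eq:phi}, the phase
$\zeta\cdot y-N\phi(x_j)$ is affine in $y$. Its slope in the first
component of $y_1$ is $M(1-\beta_1^{(n_1-j)/m})$. If $j\neq n_1$, this
has modulus at least $M/2$, and $I_{w,j}$ is negligible by nonstationary
phase with $R=\delta^{-1}$. If $j=n_1$, then, since $M$ and the $\beta_i$
are integers,
\[
N\phi(x_{n_1})\equiv M\ell_1(x_0)+M\ell_2(x_{\bar n})
=\zeta\cdot y+M\ell_1(z_1)+M\ell_2(z_2)\pmod{2\pi}.
\]
So the main terms in \eqref{eq:main} have the same argument for all these
$w$ and all $y$. For $l_1$ large they include all $w\in\Ss$, with
$u(x_{n_1})=1$. By \eqref{eq:count}, their sum has modulus
\[
\gtrapprox\delta^de^{n_1(h_1-J_1)+n_2(h_2-J_2)}.
\]
The trapped orbits with $j=n_1$ are uniformly separated, and they shadow
$\Lambda_1$ and then $\Lambda_2$. So there are
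$\lessapprox e^{n_1h_1+n_2h_2}$ of them, and the errors in
\eqref{eq:main} add up to $\lessapprox M^{-1/2}$ times the last
expression. By Lemma \ref{lem:average}, \eqref{eq:goal} holds for some
$\omega$. \qed

\subsection{Proof of \eqref{eq:goal} in case (a)}
Let $\Ss'\subset\Ss$ consist of the $w(\wa,\wb)$ such that neither $\wa$
nor $\wb$ contains the same subword of length $\lfloor\sqrt t\rfloor$ at
two different positions. The proportion discarded is
$O(t^22^{-\sqrt t})$. Take $c=1/40$ and $\sigma=e^{-C_1\sqrt t}$ with
$C_1$ large. Then for $w\in\Ss'$
\begin{equation}\label{eq:norec}
d(w_i,w_{i'})\geq\sqrt\sigma\qquad(-l_0\leq i<i'\leq\bar n+l_0+1).
\end{equation}
Indeed, otherwise the two points stay $o(1)$-close for $3m\sqrt t$ steps
in both directions. The orbit lies in $U$ and visits $U_0$ only at time
$n_1$. So $i$ and $i'$ are on the same side of $n_1$, at distance more
than $3m\sqrt t$ from it. This produces a repeated subword.

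For $w\in\Ss'$ we apply Section \ref{sec:average} with
\[
K_w=\{w_1,\dots,w_{\bar n}\},\qquad B_w=B(w_{n_1},\sigma).
\]
Suppose that $w'_j\in B_w$. By \eqref{eq:norec}, $w_i'$ is within
$\sigma$ of $w_{n_1+i-j}$ until it exits, and within $O(\sigma)$ of it
for $l_0+1$ more steps. This proves \eqref{eq:exit}. It also shows that a
trapped pair has $j=n_1$, and then $w'=w$ by Lemma \ref{lem:bv}(2). Thus
\emph{$(w,n_1)$ is the only trapped pair}.

Let $Z_w(\omega)$ be the point $x_{n_1}$ for $w$, $T_\omega$ and $y=0$,
viewed in a fixed chart around $z$. We separate these points by a
transversality argument in the spirit of \cite{Fa}; see \cite{MPV} for
related statements on horseshoes of small dimension.

\begin{lem}\label{lem:sep}
There are $|\omega^0|\leq\eta$ and $\Ss''\subset\Ss'$, with
$\#\Ss''\approx\#\Ss$, such that the points $Z_w(\omega)$, $w\in\Ss''$,
are $C^{-1}M^{-1/4}e^{-t}$-separated whenever
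$|\omega-\omega^0|\leq M^{-1/2}$.
\end{lem}

\begin{proof}
Say that $w'=w(\wa,\wb')\in\Ss$ \emph{branches at $\kappa$} from
$w=w(\wa,\wb)$ if $\wb'\neq\wb$ and their longest common prefix has
length $\kappa/m$. The two perturbed orbits start on $\pi_1^{-1}(0)$ and
stay close until time $n_1+\kappa-C$. At that time they are joined by a
short curve in the image of this disc. Pulling the curve back and using
Lemma \ref{lem:slow}, we get
\begin{equation}\label{eq:close}
|Z_w(\omega)-Z_{w'}(\omega)|\lessapprox e^{-\kappa\chi_2}
\qquad(|\omega|\leq2\eta).
\end{equation}

Let $\omega^0$ be uniformly distributed in the cube $|\omega^0|\leq\eta$.
Suppose that $w\in\Ss'$ and $\kappa\geq\ve t$. Relative to $K_w$, the
pair $(w',n_1)$ has no backward exit, and it has a forward exit
$i_+=n_1+\kappa-O(\sqrt t)$. Let $s$ be the coordinates attached to this
exit. The point $Z_w$ does not depend on $s$. By Lemma \ref{lem:kick},
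the function $e^{\kappa\chi_2}(\phi(Z_{w'})-\phi(Z_w))$ has $s$-gradient
$\gtrapprox1$ and second derivatives $\lessapprox1$. Cut the range of $s$
into cubes of side $\approx1$, on each of which one partial derivative
has constant sign and modulus $\gtrapprox1$. Fubini's theorem gives, for
$\theta>0$,
\begin{equation}\label{eq:prob}
\mathbb P\bigl(|Z_w(\omega^0)-Z_{w'}(\omega^0)|
\leq\theta e^{-\kappa\chi_2}\bigr)\lessapprox\theta .
\end{equation}

Call $w\in\Ss'$ \emph{good} if
\begin{equation}\label{eq:good}
|Z_w(\omega^0)-Z_{w'}(\omega^0)|\geq M^{-1/4}e^{-\kappa\chi_2}
\end{equation}
for every $w'$ branching at some $\kappa\geq\ve t$, and if the symmetric
condition holds for the points $w(\wa',\wb)$, with suffixes and $\chi_1$.
For fixed $\kappa$, group the $w'$ according to the
$\lceil\log M/(4m\chi_2)\rceil$ letters that follow the common prefix (or
all the remaining letters, if there are fewer). There are
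$\lessapprox M^{h_2/(4\chi_2)}$ groups. By \eqref{eq:close}, the points
$Z_{w'}$ of one group are at distances
$\lessapprox M^{-1/4}e^{-\kappa\chi_2}$ from each other. Apply
\eqref{eq:prob} to one member of each group and sum over $\kappa$. We
find that $w$ fails to be good with probability
\[
\lessapprox M^{-(1-h_1/\chi_1)/4}+M^{-(1-h_2/\chi_2)/4}.
\]
This tends to $0$, because $h_i<\chi_i$ and $\ve$ is small. Fix
$\omega^0$ for which half of $\Ss'$ is good.

By \eqref{eq:close} and interpolation along lines, $Z_w-Z_{w'}$ changes
by $\lessapprox M^{-1/2}e^{-\kappa\chi_2}$ when
$|\omega-\omega^0|\leq M^{-1/2}$. So \eqref{eq:good} persists there, with
a factor $1/2$.

Classify the good points by the last $\lceil\ve t/m\rceil$ letters of
$\wa$ and the first $\lceil\ve t/m\rceil$ letters of $\wb$. Let $\Ss''$
be the largest class. Take distinct $w=w(\wa,\wb)$ and $w''=w(\wa',\wb')$
in it. By symmetry we may assume $\wb\neq\wb'$. Put $w'=w(\wa,\wb')$.
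Then $Z_w-Z_{w'}$ lies in a narrow unstable cone, and $Z_{w'}-Z_{w''}$ in
a narrow stable cone. Hence
\[
|Z_w-Z_{w''}|\geq C^{-1}|Z_w-Z_{w'}|\geq C^{-1}M^{-1/4}e^{-t}.\qedhere
\]
\end{proof}

It remains to choose the frequencies and the amplitude. For $w\in\Ss''$,
let $\zeta^w$ be the value of $N\nabla_y\phi(x_{n_1})$ at $y=0$,
$\omega=\omega^0$. By \eqref{eq:dy} and Lemma \ref{lem:slow}, both its
components have size $\approx M$, and
$\|\partial_yx_{n_1}\|\lessapprox e^{-t}$ throughout. By interpolation,
the derivatives of $N\nabla_y\phi(x_{n_1})$ in $y$ and along lines in
$\omega$ are $\lessapprox M$. So, for $|y|\leq\delta$ and
$|\omega-\omega^0|\leq M^{-1/2}$,
\begin{equation}\label{eq:match}
|N\phi(x_{n_1})-N\phi(Z_w(\omega))-\zeta^w\cdot y|
\lessapprox M\delta(\delta+M^{-1/2})\leq2M^{-1/6}.
\end{equation}
By the pigeonhole principle, one of the $\zeta^w$, which we call $\zeta$,
is within $1$ of $\zeta^w$ for all $w$ in a set $\Ss'''\subset\Ss''$ with
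$\#\Ss'''\gtrapprox M^{-d}\#\Ss$. Put
\[
u_{w,\omega}(x)=\vartheta\bigl(NM^{-1/2}(x-Z_w(\omega))\bigr)\,
e^{\imath N\phi(Z_w(\omega))},\qquad
u_\omega=\sum_{w\in\Ss'''}u_{w,\omega}.
\]
The supports have radius $M^{-1/2}e^{-t}$, so they are disjoint by Lemma
\ref{lem:sep}. Hence $u_\omega$ is an amplitude.

Randomize all the coordinates of $\omega^0$. The function $u_{w,\omega}$
is supported in $\frac12B_w$, and it does not depend on the coordinates
that are free for $K_w$. Conditioning on the other coordinates and using
Lemma \ref{lem:average} for each $w$, we obtain
\[
\Ex\Cor'_{\bar n}(\omega,u_\omega)=\sum_{w\in\Ss'''}\Ex I_{w,n_1}
\]
up to a negligible error, where $I_{w,n_1}$ is computed with
$u_{w,\omega}$. For $|y|\leq\delta$ we have
$|x_{n_1}-Z_w|\lessapprox M^{-2/3}e^{-t}$, so the cutoff in
$u_{w,\omega}$ equals $1$ at $x_{n_1}$. By \eqref{eq:match}, the total
phase in \eqref{eq:main} is $o(1)$. Therefore
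$\operatorname{Im}I_{w,n_1}\gtrapprox\delta^de^{-n_1J_1-n_2J_2}$. Summing
over $\Ss'''$ and using $\delta^dM^{-d}=M^{-5d/3}$, we get
\eqref{eq:goal} for some $\omega$. \qed

\appendix
\section{The entropy condition for large $r$}\label{app}

We prove Corollary \ref{cor:large}. Consider the following property of a
transitive $\Co^1$ Anosov map: there are a periodic orbit $\gamma$ and
$c>0$ such that every invariant probability measure satisfies
\begin{equation}\label{eq:gap}
h(\mu)\geq\chi^u(\mu)\quad\Longrightarrow\quad
\chi^u(\mu)>\chi^u(\gamma)+c.
\end{equation}
Entropy is upper semicontinuous, $\chi^u$ is lower semicontinuous in
$(T,\mu)$, and $\chi^u(\gamma)$ is continuous in $T$. By compactness,
\eqref{eq:gap} persists on a $\Co^1$ neighborhood, with the same $c$ and
the continuation of $\gamma$.

Suppose that $pc>J(\gamma)$. Since $h\leq J$, a measure with
$h\geq\chi^u$ gives a smaller value of $h-J-p\chi^u$ than $\gamma$ does.
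So all the measures realizing $P^u(p)$ have $h<\chi^u$. The ratios
$-P^u(p)/p$ and $-P^s(q)/q$ are bounded above and away from zero. Hence
the critical $p$ and $q$ tend to infinity with $r$, locally uniformly in
$T$. So \eqref{eq:gap} and its stable analogue imply \eqref{eq:thin} for
all large $r$ on a $\Co^1$ neighborhood. By Theorem \ref{thm:gen}, it
remains to show that \eqref{eq:gap} is dense; the stable analogue follows
by inverting the map.

Let $T$ be smooth, let $\chi_*=\min\chi^u$, and let $\tau\in(0,\chi_*)$
be small. By (F2) there is a periodic orbit $\gamma$ with
\begin{equation}\label{eq:choice}
\chi^u(\gamma)-\chi_*<\tau(\chi_*-\tau)/\htop(T).
\end{equation}
In charts centered at the points of $\gamma$, choose smooth cutoffs
$0\leq\vartheta_l\leq1$, equal to $1$ near $0$, with supports shrinking
to $0$ and $\sup|x|\,|D\vartheta_l(x)|\to0$. Let $T_l$ be $T$ followed by
$x\mapsto e^{-\tau\vartheta_l(x)}x$. Then $T_l$ is $O(\tau)$-close to $T$
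in $\Co^1$, $T_l\to T$ uniformly, and
$DT_l=e^{-\tau\vartheta_l\circ T}DT+o(1)$. So the conjugacies tend to the
identity. The unstable bundles converge as well, because the projective
actions do. For $T_l$, the weakest unstable exponent of $\gamma$ is
$\chi^u(\gamma)-\tau$.

Suppose that \eqref{eq:gap} fails for infinitely many $T_l$, with
$c=1/l$. Let $\mu_l$ witness the failure, and let $\mu$ be a limit point;
it is $T$-invariant. From the definition of $\chi^u$ as a supremum, and
from $\limsup\int\vartheta_l\,d\mu_l\leq\mu(\gamma)$, we get
$\liminf\chi^u_{T_l}(\mu_l)\geq\chi^u(\mu)-\tau\mu(\gamma)$ along the
subsequence. Therefore
\[
\chi_*-\tau\mu(\gamma)\leq\chi^u(\gamma)-\tau,\qquad
\chi_*-\tau\leq h(\mu)\leq(1-\mu(\gamma))\,\htop(T).
\]
Eliminating $1-\mu(\gamma)$ contradicts \eqref{eq:choice}. So
\eqref{eq:gap} holds for $T_l$ when $l$ is large, and $\tau$ is
arbitrarily small. \qed

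\end{document}
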